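\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\unit}{\mathsf{1}}
\newcommand{\VB}{\mathsf{VB}}
\DeclareMathOperator{\id}{id}
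\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\newcommand{\step}[1]{\smallskip\noindent\underline{Step #1}\ }

\title{Normal Forms for Higher Lie Groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We introduce proper Lie $n$-groupoids and show that they are exactly the Lie $n$-groupoids which carry a Haar system. By averaging, we prove that an almost morphism from a proper higher Lie groupoid to an arbitrary Lie $n$-groupoid is close to a morphism. This gives a slice theorem for all Lie $n$-groupoids, and it extends the Weinstein--Zung linearization theorem and the rigidity of compact Lie groupoids to every $n$. We then prove a Darboux theorem for all positive shifts. On a slice through a point with compact isotropy, an $n$-shifted symplectic form on a Lie $n$-groupoid is the canonical form coming from the $n$-cotangent of the isotropy $n$-group, plus a magnetic term.
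\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In this article, we prove a linearization theorem and a Darboux theorem for Lie $n$-groupoids. They tell us when the linear objects of higher differential geometry, namely higher vector bundles and their duals, determine the nonlinear ones.

Normal and cotangent bundles matter in geometry largely because they are {\bf local models}: the first for a neighbourhood of a submanifold, the second for a symplectic manifold. For Lie groupoids both statements survive under one hypothesis, properness. By the theorem of Weinstein and Zung \cite{Wei02,Zun06,CS13}, a proper Lie groupoid is equivalent near each orbit to a linear action of a compact group. This was extended to invariant submanifolds in \cite{dHF18}, and compact Lie groupoids were shown to be rigid in \cite{dHF19,CMS20}. Zung also proved that a proper $1$-shifted symplectic groupoid is locally equivalent to the cotangent groupoid $T^*K\rightrightarrows\mathfrak k^*$ of a compact group. The counterparts in algebraic geometry are the slice theorem for stacks \cite{AHR20} and the Darboux theorem for negative shifts \cite{BBJ19}.

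For $n\ge2$, much of the linear theory is now available. Higher vector bundles are studied in \cite{dHT21} and shifted symplectic Lie $n$-groupoids in \cite{CZ23}. Ronchi and Zhu \cite{RZ24} introduced $n$-duals of simplicial vector spaces in order to describe higher cotangent bundles, and the $2$-cotangent is constructed in \cite{Ron26}. Far less is known on the nonlinear side. Cabrera and del Hoyo \cite{CdH26} linearize all structure maps but one near the units, and they list higher rigidity among their future problems. To our knowledge there has been no averaging technique for Lie $n$-groupoids, and no normal form around an orbit.

The classical definitions do not carry over. Properness of $\cX_1\to\cX_0\times\cX_0$ is not Morita invariant for $n\ge2$, and it does {\bf not} imply linearizability (Example \ref{ex:sharp}). Translation invariant measures make no sense either, since arrows have no strict composition. We call $\cX$ {\bf proper} if simplices whose boundaries stay in a compact set can be moved by homotopies into a compact set (Definition \ref{def:proper}). We define a {\bf Haar system} to be a rule for choosing a random cone over each simplex, compatibly with faces (Definition \ref{def:haar}). These two conditions turn out to be equivalent (Theorem \ref{thm:haar}). The reason is that a proper Lie $n$-groupoid has a smooth Postnikov tower, whose higher homotopy groups are locally trivial bundles of compact abelian Lie groups (Theorem \ref{thm:postnikov}).

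With this we obtain normal forms for {\bf all} $n$. A proper Lie $n$-groupoid is Morita equivalent, near any closed invariant submanifold, to a neighbourhood of the zero section in the normal $\VB$ $n$-groupoid (Theorem \ref{thm:linearization}). In particular, near a point $x$,
\[
\cX|_U\;\simeq\;\cG_x\ltimes B,
\]
where $\cG_x$ is the isotropy $n$-group and $B$ is a ball in the normal space to the orbit. Proper families of Lie $n$-groupoids are locally trivial (Corollary \ref{cor:rigidity}). Without any assumption on $\cX$, every morphism from a compact higher group to $\cX$ extends to a linear slice (Corollary \ref{cor:slice}).

Now let $\omega$ be an $n$-shifted symplectic form on $\cX$, and assume only that $\cG_x$ is compact. Our {\bf Darboux theorem} (Theorem \ref{thm:darboux}) gives coordinates on the slice in which, up to gauge equivalence,
\[
\omega= d\theta+\pr^*(\omega|_{\cG_x}).
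\]
Here $\theta$ is the tautological $1$-form on the degree zero part of the $n$-cotangent of $\cG_x$. For $n=1$ this is Zung's theorem. For $n\ge2$ the second term cannot be dropped, and if $\cX$ is proper its orbit space is an integral affine orbifold (Proposition \ref{prop:affine}).

The main analytic step is Theorem \ref{thm:almost}: an almost morphism from a proper higher groupoid to an {\bf arbitrary} Lie $n$-groupoid is close to a morphism. It is proved by iterated averaging, a method due to Grove, Karcher and Ruh \cite{GKR74} for compact groups and applied to groupoids by Zung \cite{Zun06}. Their formulas rely on the multiplication of the target. We replace it by horn filling, which produces an exact morphism on cones, and then average over the cones.

We point out two limits of our results. The Weinstein--Zung theorem is an input to Theorem \ref{thm:postnikov}. Also, the maps we construct commute with faces but need not commute with degeneracies, so our normal forms hold up to Morita equivalence and not level by level.

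\section{Preliminary: Higher Lie groupoids, stacks and higher vector bundles}

All manifolds are finite-dimensional, Hausdorff and second countable. The integers $m,n\ge1$ are finite. For standard facts on Kan complexes we refer to \cite{May67,GJ09}.

\subsection{Lie \texorpdfstring{$n$}{n}-groupoids and homotopies}

\begin{definition}[\cite{Hen08,Zhu09}]
A \textbf{Lie $n$-groupoid} is a simplicial manifold $\cX$ whose horn projections $p^k_j:\cX_k\to\Lambda^k_j(\cX)$ are surjective submersions for $k\ge1$ and diffeomorphisms for $k>n$. It is a \textbf{Lie $n$-group} if $\cX_0$ is a point.
\end{definition}

We write $\partial^k(\cX)\subseteq\cX_{k-1}^{k+1}$ for the closed subspace of compatible tuples of faces, and $\unit_x$ for the totally degenerate simplices on a vertex $x$. If $T$ is obtained from a vertex by finitely many horn attachments, then $\hom(T,\cX)$ is a manifold, and each attachment induces a surjective submersion. In particular, all face maps are surjective submersions.

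A simplex of dimension $k\ge n$ is determined by its $n$-faces. A compatible family of $n$-faces comes from a simplex exactly when it does so on each $(n+1)$-face. If $T^k_j\subseteq\Delta[k]$ is the union of the $n$-faces containing the vertex $j$, then
\begin{equation}\label{eq:star}
\cX_k\cong\hom(T^k_j,\cX),
\end{equation}
because the other faces can be attached along horns of dimension greater than $n$.

The space of \textbf{homotopies} between $k$-simplices is
\[
P_k=\{h\in\cX_{k+1}\mid d_ih=d_is_kd_{k+1}h\ \text{ for all } i<k\}.
\]
For $h\in P_k$ we write $d_{k+1}h\sim d_kh$. Both $d_k$ and $d_{k+1}:P_k\to\cX_k$ are base changes of horn projections, hence surjective submersions. Homotopic simplices have the same boundary, and for $k\ge n$ they are equal. Two fillers of the same horn have homotopic missing faces. For $k=0$ the equivalence classes are the \textbf{orbits}, and $|\cX|$ denotes the orbit space. For an invariant submanifold $S\subseteq\cX_0$, the simplices with vertices in $S$ form a Lie $n$-groupoid $\cX|_S$.

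Let $n\ge2$. For $z\in\cX_n$, let $E(z)$ be the set of $n$-simplices with the same boundary as $z$. Then $A_v:=E(\unit_v)$ is the abelian group $\pi_n(\cX,v)$. If $v$ is the last vertex of $z$, it acts freely and transitively on $E(z)$. By the homotopy addition theorem, for $w\in\cX_{n+1}$,
\begin{equation}\label{eq:addition}
(a_0\cdot d_0w,\dots,a_{n+1}\cdot d_{n+1}w)\ \text{bounds a simplex}\iff\sum_i(-1)^ia_i=0,
\end{equation}
where $a_{n+1}$ is transported along the last edge of $w$.

\begin{lemma}\label{lem:action}
The bijection $A_v\to E(z)$, its inverse, and the transport of $A$ along edges are composites of faces, degeneracies and inverses of horn projections. In particular, they are smooth in all variables.
\end{lemma}

\begin{proof}
Let $z'=d_0s_nz$. In the horn $p^{n+1}_{n+1}(s_nz)$, replace the face $z'$ by $a\cdot z'$ and fill. By \eqref{eq:addition}, the new last face is $((-1)^na)\cdot z$. Filling an $(n+1,0)$-horn reverses this operation. After $n$ iterations, $z\mapsto z'$ reaches $\unit_v$, and the signs multiply to $(-1)^n$. Inversion in $A_v$ is also given by a horn filler, so the first two claims follow. For the transport along $e$, use a degeneracy of $e$ with last edge $e$ in place of $s_nz$.
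\end{proof}

\subsection{Stacks and shrinkings}\label{sec:stacks}

The \textbf{stack} $[\cX]$ is the homotopy colimit of the $\cX_k$ in hypercomplete sheaves of spaces on manifolds. Its stalks are the Kan complexes of germs of smooth maps $(\R^d,0)\to\cX_\bullet$, and equivalences are detected on stalks \cite{NSS15}. By a \textbf{Morita equivalence} we mean an equivalence of stacks. This agrees with the definition by hypercovers; see \cite{Pri13,Nui18} and \cite[Remark 2.3]{CZ23}.

The homotopy colimit depends only on the face maps \cite[Lemma 6.5.3.7]{Lur09}. So a semi-simplicial manifold $\cD$ also has a stack $[\cD]$, whose stalks are fat realizations. Every smooth \textbf{face-preserving} map induces a morphism of stacks.

\begin{definition}
A \textbf{shrinking} of $\cX$ is a family of open subsets $\cC_k\subseteq\cX_k$, closed under the face maps, with two properties: $\cC_0$ meets every orbit, and every simplex of positive dimension with faces in $\cC$ is homotopic to a simplex of $\cC$.
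\end{definition}

\begin{lemma}\label{lem:shrinking}
For a shrinking $\cC$ of $\cX$, the morphism $[\cC]\to[\cX]$ is an equivalence.
\end{lemma}

\begin{proof}
Since $\cC_k$ is open and $d_{k+1}:P_k\to\cX_k$ is a submersion, the two properties pass to stalks. On a stalk we use the classical argument for Eilenberg subcomplexes. By induction on $k$, choose for every $k$-simplex $x$ a map from $\Delta[k]\times\Delta[1]$ which starts at $x$ and ends at a simplex $r(x)$ of $\cC$. We do this compatibly with faces, and we take the constant homotopy when $x$ lies in $\cC$. Then $r$ is a face-preserving retraction onto $\cC$, and on fat realizations it is homotopic to the identity.
\end{proof}

\subsection{Higher vector bundles and isotropy}

A \textbf{representation} of $\cX$ is a vector bundle $E\to\cX_0$ with linear isomorphisms $E_{d_0e}\to E_{d_1e}$, smooth in $e\in\cX_1$ and compatible with all $2$-simplices. It defines a Lie $n$-groupoid $\cX\ltimes E$, whose $k$-th level is the pullback of $E$ along the last vertex. Its structure maps are fibrewise isomorphisms. For an invariant open subset $B\subseteq E$, we write $\cX\ltimes B$ for the restriction to $B$.

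A \textbf{higher vector bundle} $\cV\to\cX$ is a simplicial vector bundle whose horn projections are fibrewise surjective \cite{dHT21}. Examples are $T\cX$, $\cX\ltimes E$, and their pullbacks. The fibres over the simplices $\unit_x$ form a simplicial vector space $\cV^x$, whose homology we denote by $H_q(\cV)_x$. By the Kan property, an edge $e$ identifies the homologies at its two ends. In degree $0$ this identification is $[d_0v]\mapsto[d_1v]$ for $v\in\cV_1|_e$. We call $\cV$ \textbf{regular} if all $H_q(\cV)$ have locally constant rank. They are then representations.

The \textbf{normal space} at $x$ is $W_x:=H_0(T\cX)_x$. The \textbf{isotropy $n$-group} $\cG_x$ consists of the simplices all of whose vertices equal $x$.

\begin{lemma}\label{lem:isotropy}
$\cG_x$ is a Lie $n$-group, $W_x$ is a representation of it, and $H_n(T\cG_x)=H_n(T\cX)_x$.
\end{lemma}

\begin{proof}
Let $e$ be an edge with $d_0e=x$ and $d_1e=y$. At $e$, the image of the differential of $d_1:d_0^{-1}(x)\to\cX_0$ lies in the kernel of $T_y\cX_0\to W_y$. Filling horns of $T\cX$ over $s_0e$ shows that it equals this kernel. As $W_y\cong W_x$, the map has locally constant rank. So $(\cG_x)_1$ is a submanifold with tangent spaces $\ker d_0\cap\ker d_1$.

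For $k\ge2$ a horn contains all vertices, so the horn projections of $\cG_x$ are base changes of those of $\cX$. By induction, $\cG_x$ is a Lie $n$-group whose tangent vectors are those with vanishing vertices. The other two claims follow.
\end{proof}

\section{Properness, Postnikov towers and Haar systems}

\subsection{Proper Lie \texorpdfstring{$n$}{n}-groupoids}

\begin{definition}\label{def:proper}
A Lie $n$-groupoid $\cX$ is \textbf{proper} if, for every $k\ge1$ and every compact $K\subseteq\partial^k(\cX)$, there is a compact $K'\subseteq\cX_k$ such that every simplex with boundary in $K$ is homotopic to a simplex in $K'$. A proper Lie $n$-group is called \textbf{compact}.
\end{definition}

For $k>n$ the condition is automatic, and for $k=n$ it says that $\cX_n\to\partial^n(\cX)$ is a proper map. So for $n=1$ we recover the usual notion. Properness clearly passes to $\cX|_S$, $\cG_x$ and $\cX\ltimes B$. The levels of a compact Lie $n$-group need not be compact.

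\begin{proposition}
If $\cY\to\cX$ is a hypercover, then $\cY$ is proper if and only if $\cX$ is.
\end{proposition}

\begin{proof}
Fix a free ultrafilter on $\N$, and let $\cX^c\subseteq\cX^{\N}$ consist of the sequences of simplices which converge along it. Convergent sequences lift along surjective submersions. Hence $\cX^c$ is a Kan complex, and both $\cY^c\to\cX^c$ and $\cY^{\N}\to\cX^{\N}$ are trivial fibrations.

We claim that $\cX$ is proper if and only if every simplex of $\cX^{\N}$ of positive dimension with boundary in $\cX^c$ is homotopic to a simplex of $\cX^c$. The forward direction follows from local compactness. If properness fails for $K$, exhaust $\cX_k$ by compact sets $K'_i$, each interior to the next. Choose $x_i$ with boundary in $K$ and not homotopic into $K'_i$. Then $(x_i)$ violates the condition.

The condition says that $\cX^c\to\cX^{\N}$ is a homotopy equivalence onto a union of components. It therefore holds for $\cX$ exactly when it holds for $\cY$.
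\end{proof}

\begin{example}
A Lie $n$-groupoid with compact levels is proper. An instance is the Eilenberg--MacLane object $K(T,n)$ of a torus $T$. If $\cX\to\cY$ is a Kan fibration which is a proper map at each level, and $\cY$ is proper, then lifting homotopies shows that $\cX$ is proper. This covers the higher circle gerbes over proper Lie groupoids, among them the finite-dimensional String $2$-group of \cite{SP11}.
\end{example}

\subsection{The Postnikov tower}

The truncation $\tau_{n-1}\cX$ agrees with $\cX$ below dimension $n-1$. From that dimension on, it identifies two simplices when their corresponding $(n-1)$-faces are homotopic. It is an $(n-1)$-groupoid in sets, but in general it is not a simplicial manifold \cite{Hen08}.

We use the Weinstein--Zung theorem \cite{Wei02,Zun06,CS13} in the following form. Through each object $x$ of a proper Lie groupoid there is a \textbf{slice} $\Sigma$, transverse to the orbits and meeting the orbit of $x$ only in $x$. The restriction of the groupoid to $\Sigma$ is isomorphic to the action groupoid of the isotropy group on a ball in the normal space.

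\begin{theorem}[Smooth Postnikov tower]\label{thm:postnikov}
Let $\cX$ be a proper Lie $n$-groupoid with $n\ge2$, and let $\cY=\tau_{n-1}\cX$.
\begin{enumerate}
\item $Q=\cX_{n-1}/\!\sim$ is a manifold. The maps $q:\cX_{n-1}\to Q$ and $P_{n-1}\to\cX_{n-1}\times_Q\cX_{n-1}$ are surjective submersions. The groups $A_v$ form a locally trivial bundle of compact abelian Lie groups over $\cX_0$.
\item $\cY$ is a proper Lie $(n-1)$-groupoid.
\item The boundary map $\partial:\cX_n\to M:=\cY_n\times_{Q^{n+1}}\cX_{n-1}^{n+1}$ is a proper surjective submersion.
\end{enumerate}
\end{theorem}

\begin{proof}
\step{1} Homotopies between $(n-1)$-simplices are composed and inverted by the unique fillers in $\cX_{n+1}$. So $P_{n-1}\rightrightarrows\cX_{n-1}$ is a Lie groupoid. It is proper, because $\cX_n\to\partial^n(\cX)$ is proper. Let $v:\cX_{n-1}\to\cX_0$ be the last vertex. This is a submersion, and it is invariant because $n\ge2$. The isotropy group at $x$ is $I_x=E(s_{n-1}x)$, which is diffeomorphic to $A_{v(x)}$ by Lemma \ref{lem:action}.

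Take a slice $\Sigma$ at $x$, on which $I_x$ acts linearly. Then $v|_\Sigma$ is an $I_x$-invariant submersion. If $y\in\Sigma$ and $v(y)=v(x)$, the stabilizer of $y$ is a closed subgroup of $I_x$ diffeomorphic to $I_x$. It has the same dimension and the same number of components, so it equals $I_x$. Thus $I_x$ acts trivially on $\ker dv\subseteq T_x\Sigma$ and on the quotient $T_{v(x)}\cX_0$. Being compact, it acts trivially on $T_x\Sigma$, hence on $\Sigma$.

Near $x$, the groupoid is therefore the product of $I_x$, the manifold $\Sigma$ and a pair groupoid. Its orbit space $Q$ is Hausdorff by properness. This proves (1).

\step{2} Horns of dimension at most $n-1$ are the same for $\cX$ and $\cY$, so $\cY$ satisfies the Kan conditions in these dimensions. The map $\Lambda^n_j(\cX)\to\Lambda^n_j(\cY)$ is a base change of $q^n$. Hence $\cX_n\to\cY_n\cong\Lambda^n_j(\cY)$ is a surjective submersion for every $j$. This gives $\cY_n$ a smooth structure independent of $j$, and $M$ is a manifold.

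Let $b(t)=(b_0(t),\dots,b_n(t))$ be a germ of a smooth family in $M$. Choose a smooth filler $z(t)$ of the horn $(b_0,\dots,b_{n-1})$. Then $q(d_nz)=q(b_n)$, since fillers in $\cY_n$ are unique. By (1), there is a smooth homotopy $h(t)$ from $d_nz(t)$ to $b_n(t)$. In the horn $p^{n+1}_{n-1}(s_{n-1}z)$, replace the last face by $h$ and fill. The new face $z'(t)$ has boundary $b(t)$.

If $b(0)=\partial z_0$, we may take $z(0)=z_0$ and $h(0)$ degenerate, and then $z'(0)=z_0$. So $\partial$ is surjective and has local sections through every point. It is proper by assumption. This proves (3).

\step{3} Let $k>n$. To lift a map $T^k_j\to\cY$ to $\cX$, we lift its $(n-1)$-faces along $q$ and then its $n$-faces along $\partial$. By \eqref{eq:star}, the map $\cX_k\to\hom(T^k_j,\cY)\cong\Lambda^k_j(\cY)$ is therefore a surjective submersion. Inductively, $\cY_k$ is a quotient manifold of $\cX_k$ and its horn projections are diffeomorphisms. So $\cY$ is a Lie $(n-1)$-groupoid. In dimensions $k\le n-1$ it has the same boundaries and the same homotopy classes as $\cX$, so it is proper.
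\end{proof}

By (1), truncation commutes with passing to stalks. Iterating the theorem gives the following.

\begin{corollary}\label{cor:sheaves}
If $\cX$ is proper, then $\tau_1\cX$ is a proper Lie groupoid which presents the $1$-truncation of $[\cX]$. For $k\ge2$, the $k$-th homotopy sheaf of $[\cX]$ over $\cX_0$ is represented by a locally trivial bundle $\pi_k(\cX)$ of compact abelian Lie groups.
\end{corollary}

In particular $|\cX|=|\tau_1\cX|$ is locally compact and metrizable.

\subsection{Haar systems}

A \textbf{probability density along} a submersion is a smooth non-negative density on its fibres, of mass one on each fibre, whose support is proper over the base. Every surjective submersion has one, by a partition of unity. Such densities can be pulled back along base changes and composed.

We call $\sigma\in\cX_{k+1}$ a \textbf{cone} over $g\in\cX_k$ if $d_{k+1}\sigma=g$. Its last vertex is the \textbf{apex}. For $i\le k$, the face $d_i\sigma$ is a cone over $d_ig$.

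\begin{definition}\label{def:haar}
A \textbf{Haar system} on $\cX$ consists of probability densities $\mu=(\mu_g)$ along $d_{k+1}:\cX_{k+1}\to\cX_k$, for all $k\ge0$, such that
\begin{equation}\label{eq:haar}
(d_i)_*\mu_g=\mu_{d_ig},\qquad g\in\cX_k,\quad k\ge1,\quad 0\le i\le k.
\end{equation}
A family of open subsets $\cD_k\subseteq\cX_k$ is \textbf{stable} if it is closed under the face maps and $\supp\mu\cap d_{k+1}^{-1}(\cD_k)\subseteq\cD_{k+1}$ for all $k$.
\end{definition}

For $n=1$ these are the normalized proper Haar systems, and the next theorem is known \cite{Cra03,CM19}.

\begin{theorem}[Haar systems]\label{thm:haar}
A Lie $n$-groupoid $\cX$ has a Haar system if and only if it is proper. In that case the Haar system can be chosen together with a stable shrinking $\cC$, such that $\unit_x\in\cC$ for all $x\in\cC_0$ and the closure of each $\cC_k$ is proper over $|\cX|$.
\end{theorem}

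\begin{proof}
Suppose that $\mu$ is a Haar system and that $g\in\cX_k$ has boundary in a compact set $K$. Take a cone $\sigma$ over $g$ at which $\mu_g$ is positive. By \eqref{eq:haar}, $d_i\sigma\in\supp\mu$ for $i\le k$. So the horn $p^{k+1}_{k+1}\sigma$ lies in a compact set depending only on $K$. As $p^{k+1}_{k+1}$ is open and surjective, this horn has a filler in a fixed compact set. The last face of that filler is homotopic to $g$. Thus $\cX$ is proper.

We prove the converse by induction on $n$.

\step{1} Let $n=1$. By \cite[\S2.1]{Cra03}, there are smooth invariant densities $\lambda_x$ on the fibres $d_1^{-1}(x)$ and a cut-off function $\chi\ge0$ on $\cX_0$. The support of $\chi$ is proper over $|\cX|$, and $(\chi\circ d_0)\lambda_x$ has mass one. A cone over $g$ is determined by its edge between the apex and any one vertex $x$ of $g$. In this coordinate we set $\mu_g=(\chi\circ d_0)\lambda_x$. By invariance, the choice of vertex does not matter, and this gives \eqref{eq:haar}.

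Take an open neighbourhood of $\supp\chi$ whose closure is proper over $|\cX|$. The simplices with all vertices in it form the required $\cC$.

\step{2} Let $n\ge2$. We use the notation of Theorem \ref{thm:postnikov}, and we assume that $\mu^{\cY}$ and $\cC^{\cY}$ have been constructed on $\cY$. Choose a probability density $\kappa$ along $q$. For $g\in\cX_k$ with image $\bar g\in\cY_k$, let $\mu_g$ be the law of the cone $\sigma$ obtained by three successive random choices.
\begin{enumerate}
\item[(a)] Choose a cone $\bar\sigma$ over $\bar g$ according to $\mu^{\cY}_{\bar g}$.
\item[(b)] Lift the $(n-1)$-faces of $\bar\sigma$ which contain the apex, independently and according to $\kappa$.
\item[(c)] Choose $\sigma$ uniformly among the cones over $g$ which lift $\bar\sigma$ and have these $(n-1)$-faces.
\end{enumerate}
We explain (c). If $k+1<n$, there is exactly one such cone. Otherwise, by \eqref{eq:star}, such a cone amounts to arbitrary lifts along $\partial$ of the $n$-faces containing both the vertex $0$ and the apex $v$. In particular such cones exist. By \eqref{eq:addition}, they form a torsor under the compact group
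\[
Z=Z^n(\Delta[k+1],\Delta[k];A_v)
\]
of normalized $n$-cocycles vanishing on the base of the cone. ``Uniformly'' refers to the invariant probability measure of this torsor.

Evaluation on the $n$-faces just mentioned identifies $Z$ with a power of $A_v$. So the measure in (c) is a product of invariant measures on fibres of $\partial$. These form a probability density along $\partial$, by Theorem \ref{thm:postnikov} and Lemma \ref{lem:action}. We have thus written $d_{k+1}$ as a composite of base changes of $d^{\cY}_{k+1}$, $q$ and $\partial$, each with a probability density. Hence $\mu$ is a probability density along $d_{k+1}$.

Now restrict the procedure to the face $d_i$, with $i\le k$. Choice (a) becomes choice (a) for $d_ig$ by induction. Choice (b) does so by independence. The restriction of $Z$ to the face is surjective, since the face is a retract of $\Delta[k+1]$ by a retraction preserving the base. An equivariant map of torsors over a surjective homomorphism of compact groups preserves the invariant probability measures. So choice (c) also restricts correctly, and \eqref{eq:haar} holds.

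\step{3} Let $O\subseteq\cX_{n-1}$ be an open set, with closure proper over $Q$, which contains $\supp\kappa$ and all the $\unit_x$. Let $\cC$ consist of the simplices lying over $\cC^{\cY}$ whose $(n-1)$-faces are all in $O$. It is stable by construction. Its closures are proper over $|\cX|$, because $q|_{\overline O}$ and $\partial$ are proper.

It remains to check that $\cC$ is a shrinking. Let $g\in\cX_k$ have its faces in $\cC$. If $k<n-1$, a homotopy in $\cY$ moves $g$ into $\cC$, and this homotopy lifts to $\cX$. If $k\ge n-1$, then $\bar g\in\cC^{\cY}$, because homotopy in $\cY_k$ is equality. For $k=n-1$ we then replace $g$ by a lift of $\bar g$ in $O$. For $k\ge n$ we already have $g\in\cC$.
\end{proof}

\section{Averaging: duals and almost morphisms}

In this section $\cG$ is a proper Lie $m$-groupoid with a Haar system $\mu$.

\subsection{Linear averaging and the cohomology of duals}

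For a representation $E$, a $p$-cochain is a section of $(\cG\ltimes E)_p\to\cG_p$. We identify fibres by the face maps, so that $\delta=\sum_i(-1)^id_i^*$. The following extends \cite[Prop.~1]{Cra03}.

\begin{proposition}\label{prop:vanishing}
$H^p(\cG,E)=0$ for all $p>0$.
\end{proposition}

\begin{proof}
For a $p$-cochain $c$, set $(hc)(g)=(-1)^p\int c\,d\mu_g$. By \eqref{eq:haar}, $h\delta+\delta h=\id$ in positive degrees.
\end{proof}

\begin{remark}
In Theorem \ref{thm:postnikov}, $[\cX]\to[\cY]$ is an $n$-gerbe banded by $A$. It is therefore determined by a class in $H^{n+1}([\cY],A)$ \cite[\S7.2.2]{Lur09}. If $A$ is a torus bundle with lattice $\Lambda$, Proposition \ref{prop:vanishing} and the exponential sequence identify this group with $H^{n+2}([\cY],\Lambda)$. In this case the Postnikov invariant is purely topological.
\end{remark}

For a higher vector bundle $\cV\to\cG$, let $H^\bullet_{\rm lin}(\cV)$ be the cohomology of the complex $(\Gamma(\cV_\bullet^*),\delta)$ of fibrewise linear functions. A normalized linear $q$-cocycle is a fibrewise linear simplicial map $\cV\to B^q\R$. Over each $x\in\cG_0$ it restricts to a vertex of the $q$-dual $(\cV^x)^{q*}$ of \cite{RZ24}, whose set of components is $H_q(\cV)_x^*$. We show that these fibrewise duals determine everything. For $m=1$, compare \cite{AC13}.

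\begin{proposition}\label{prop:duals}
If $\cV$ is regular, restriction to the fibres $\cV^x$ is an isomorphism from $H^q_{\rm lin}(\cV)$ onto the space of invariant sections of $H_q(\cV)^*$.
\end{proposition}

\begin{proof}
We use Dress's construction of the Serre spectral sequence \cite{Dre67}. Let $S_{p,q}\to\cG_p$ have as its fibre over $g$ the space of simplicial maps $\Delta[p]\times\Delta[q]\to\cV$ covering $g\circ\pr_1$. This is a vector bundle, because $\Delta[p]\times\Delta[q]$ is obtained from its first vertex by horn attachments. By the Eilenberg--Zilber theorem, the double complex $\Gamma(S_{p,q}^*)$ computes $H_{\rm lin}(\diag S)$. Degeneracies give maps
\[
a:\cV=S_{\bullet,0}\to\diag S,\qquad b:\cV|_{\cG_0}=S_{0,\bullet}\to\diag S.
\]

For fixed $q$, a contraction of $\Delta[q]$ shows that $\cV\to S_{\bullet,q}$ is a linear simplicial homotopy equivalence. So $a^*$ is an isomorphism.

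For fixed $p$, restriction to a vertex of $\Delta[p]$ is a weak equivalence from each fibre of $S_{p,\bullet}$ to a fibre $\cV^x$. By regularity, the differentials in the $q$-direction have locally constant rank. The other spectral sequence therefore has $E_2^{p,q}=H^p(\cG,H_q(\cV)^*)$. By Proposition \ref{prop:vanishing}, $b^*$ is an isomorphism onto the invariant sections.

Finally, restriction to the diagonal of $\Delta[k]\times\Delta[k]$ gives $r:\diag S\to\cV$. We have $ra=\id$, and $rb$ is the inclusion of the fibres. The claim follows.
\end{proof}

\begin{lemma}\label{lem:splitting}
Let $\psi:\cV\to\cG\ltimes E$ be a morphism of higher vector bundles over $\cG$ which is surjective at level $0$. Then there is a face-preserving bundle map $\xi:\cG\ltimes E\to\cV$ with $\psi\xi=\id$.
\end{lemma}

\begin{proof}
Choose a splitting $a_0$ of $\psi_0$, and choose fibrewise linear fillers for the $(k,k)$-horns of $\cV$. Define $a_k:(\cG\ltimes E)_k\to\cV_k$ inductively as the filler of $(a_{k-1}d_i)_{i<k}$. Then $a$ commutes with all faces except the last. We have $\psi a=\id$, as this can be checked on the last vertex. Set
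\[
\xi_k(g)=\int d_{k+1}\circ a_{k+1}(\sigma)\circ d_{k+1}^{-1}\,d\mu_g(\sigma).
\]
Then $\psi\xi=\id$. The identity $d_id_{k+1}=d_kd_i$ for $i\le k$, together with \eqref{eq:haar}, gives $d_i\xi_k=\xi_{k-1}d_i$.
\end{proof}

\subsection{Almost morphisms}

We now run the proof of Lemma \ref{lem:splitting} with a nonlinear target. Let $\cX$ be any Lie $n$-groupoid, and fix closed embeddings $\cX_k\subseteq\R^N$ for $k\le n+2$. Let $\cD\subseteq\cG$ be a stable family with every $\cD_k$ relatively compact. Riemannian metrics on the $\cG_k$ define $C^r$-norms $\|\cdot\|_r$ for functions on $\cD_k$.

An \textbf{almost morphism} is a family of smooth maps $u_k:\cD_k\to\cX_k$, for $k\le n+1$, with all $C^r$-norms finite. Its \textbf{defect} is
\[
F(u)=(d_iu_k-u_{k-1}d_i)_{1\le k\le n+1,\ 0\le i\le k}.
\]
If $F(u)=0$, then $u$ extends uniquely to a face-preserving map $\cD\to\cX$, by horn filling.

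\begin{theorem}[Almost morphisms are close to morphisms]\label{thm:almost}
Let $K_k\subseteq\cX_k$ be compact sets. There are $\varepsilon,c>0$, independent of $\cG$ and $\cD$, with the following property. For every almost morphism $u$ with $u_k(\cD_k)\subseteq K_k$ and $\|F(u)\|_0<\varepsilon$, there is a smooth face-preserving map $Ru:\cD\to\cX$ with
\[
\|Ru-u\|_0\le c\,\|F(u)\|_0 .
\]
The map $Ru$ does not depend on the $K_k$, and $R$ commutes with restriction to smaller stable families.
\end{theorem}

\begin{proof}
\step{1} We define one averaging step. Fix smooth retractions $\rho_k$ from neighbourhoods of $\cX_k$ in $\R^N$ onto $\cX_k$. Fix smooth maps $\varphi_k(x,\ell)\in\cX_k$, defined for $x\in\cX_k$ and horns $\ell$ near $p^k_kx$, such that
\[
p^k_k\varphi_k(x,\ell)=\ell,\qquad \varphi_k(x,p^k_kx)=x.
\]
They exist because $p^k_k$ is a submersion: lift short geodesics with an Ehresmann connection. For $k>n$, $\varphi_k$ is the unique filler and its first argument is not needed.

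Set $\tilde u_0=u_0$ and
\begin{align*}
\tilde u_k&=\varphi_k\big(u_k,(\tilde u_{k-1}d_i)_{i<k}\big), && 1\le k\le n+2,\\
v_k&=d_{k+1}\tilde u_{k+1}:\cD_{k+1}\to\cX_k, && 0\le k\le n+1,\\
\bar v_k(g)&=\int v_k\,d\mu_g,\qquad u'_k=\rho_k\bar v_k, && 0\le k\le n+1.
\end{align*}
By induction, $d_i\tilde u_k=\tilde u_{k-1}d_i$ for $i<k$, and the tuple in the first line is a horn. Consequently $v$ is an \emph{exact} morphism on cones:
\begin{equation}\label{eq:exact}
d_iv_k=v_{k-1}d_i,\qquad 0\le i\le k .
\end{equation}
The integrals make sense because $\cD$ is stable.

Let $K_k'$ be compact neighbourhoods of the $K_k$. We apply these formulas to maps $u$ with values in $K'$. The $C^0$-estimates below, taken in order, show that if $\|F(u)\|_0$ is small in terms of $\cX$ and $K'$, then all arguments stay in fixed compact subsets of the domains of $\varphi_k$ and $\rho_k$. We may therefore treat all smooth maps involved as compactly supported maps between Euclidean spaces.

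\step{2} We estimate $u'-u$ and $F(u')$. Write $f_r=\|F(u)\|_r$. For $r\ge1$, the symbol $\lesssim$ allows a constant depending on the fixed data, on $r$, and on an upper bound for $\|u\|_{r-1}$. A function $a$ built from $u$ has \emph{order} $0$ if $\|a\|_0\le c$ and $\|a\|_r\lesssim1+\|u\|_r$ for all $r\ge1$. It has \emph{order} $p\in\{1,2\}$ if
\begin{equation}\label{eq:order}
\|a\|_0\le c f_0^{\,p},\qquad \|a\|_r\lesssim f_{r-1}^{\,p-1}\big(f_r+f_{r-1}\|u\|_r\big)\quad\text{for all } r\ge1 .
\end{equation}
Here $c$ depends only on $K'$ and the choices made for $\cX$. Order $p$ implies $\|a\|_{r-1}\lesssim f_{r-1}^{\,p}$. Clearly $u$ has order $0$ and $F(u)$ has order $1$. We use three rules.

First, pullback along a face map and integration against $\mu$ preserve the order. Indeed, they do not increase $\|\cdot\|_0$. They are bounded for each $\|\cdot\|_r$, by relative compactness and differentiation under the integral sign.

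Second, a smooth function of quantities of order $0$ has order $0$, by the chain rule. So all the maps in Step 1 have order $0$.

Third, orders add under products as long as the sum is at most $2$. This follows from $\|ab\|_r\lesssim\|a\|_r\|b\|_{r-1}+\|a\|_{r-1}\|b\|_r$.

Write $a\equiv_pb$ if $a-b$ has order $p$. If $a,b$ have order $0$ and $a\equiv_1b$, then Taylor's formula with integral remainder gives, for any smooth $\Phi$,
\begin{equation}\label{eq:taylor}
\Phi(a)\equiv_1\Phi(b),\qquad \Phi(a)\equiv_2\Phi(b)+\Phi'(b)(a-b).
\end{equation}

We have $\tilde u_k\equiv_1u_k$ for $k\le n+1$. Indeed, by induction $(\tilde u_{k-1}d_i)_{i<k}\equiv_1p^k_ku_k$, and we apply $\varphi_k(u_k,\cdot)$. Hence
\begin{equation}\label{eq:close}
v_k\equiv_1u_kd_{k+1}
\end{equation}
for $k\le n$. By \eqref{eq:exact}, the faces of the two sides of \eqref{eq:close} for $k=n+1$ agree to order $1$. An $(n+1)$-simplex is a smooth function of its faces, so \eqref{eq:close} holds for $k=n+1$ too. Integrating gives $\bar v_k\equiv_1u_k$. Therefore $u'\equiv_1u$ and $v_k\equiv_1\bar v_kd_{k+1}$.

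Apply \eqref{eq:taylor} to $a=v_k$ and $b=\bar v_kd_{k+1}$, and integrate. The linear term has mean zero, so
\[
\int\Phi(v_k)\,d\mu\;\equiv_2\;\Phi(\bar v_k).
\]
For $\Phi=\rho_k$ this says $u'_k\equiv_2\bar v_k$. For $\Phi=d_i\rho_k$, using \eqref{eq:exact} and \eqref{eq:haar}, we obtain
\[
d_iu'_k\;\equiv_2\int d_iv_k\,d\mu=\int v_{k-1}d_i\,d\mu=\bar v_{k-1}d_i\;\equiv_2\;u'_{k-1}d_i .
\]
In summary, $u'-u$ has order $1$ and $F(u')$ has order $2$.

\step{3} We iterate, with $u^0=u$ and $u^{\nu+1}=(u^\nu)'$. By Step 2,
\[
\|F(u^{\nu+1})\|_0\le c\|F(u^\nu)\|_0^2,\qquad \|u^{\nu+1}-u^\nu\|_0\le c\|F(u^\nu)\|_0 .
\]
For small $\varepsilon$ the defect is at least halved at each step. The total displacement is then at most $2c\|F(u)\|_0$, so all iterates take values in $K'$ and converge uniformly.

We prove by induction on $r$ that $u^\nu$ converges in $C^r$ and that $\sum_\nu\|F(u^\nu)\|_r<\infty$. Assume this for $r-1$, and put
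\[
\alpha_\nu=\|F(u^\nu)\|_{r-1},\qquad \beta_\nu=\|F(u^\nu)\|_r,\qquad \gamma_\nu=\|u^\nu\|_r .
\]
By \eqref{eq:order}, there is $C\ge1$, independent of $\nu$, such that
\[
\beta_{\nu+1}\le C\alpha_\nu(\beta_\nu+\gamma_\nu),\qquad \|u^{\nu+1}-u^\nu\|_r\le C(\beta_\nu+\alpha_\nu\gamma_\nu).
\]
Then $e_\nu=\gamma_\nu+C\beta_\nu$ satisfies $e_{\nu+1}\le(1+2C^2\alpha_\nu)e_\nu$. As $\sum\alpha_\nu<\infty$, the sequence $e_\nu$ is bounded. The two inequalities now show that $\sum\beta_\nu<\infty$ and that $u^\nu$ converges in $C^r$.

So $Ru=\lim u^\nu$ is smooth and has zero defect. It is defined by formulas involving only $\rho$, $\varphi$ and $\mu$, which gives the last claim.
\end{proof}

\section{Slices, linearization and rigidity}

\subsection{Slices}

We first show that linear maps into a tangent bundle can be exponentiated. The target need not be proper.

\begin{theorem}[Exponential maps]\label{thm:exp}
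Let $f:\cG\to\cX$ be a simplicial map from a proper Lie $m$-groupoid to a Lie $n$-groupoid. Let $E$ be a representation of $\cG$, and let $\xi:\cG\ltimes E\to f^*T\cX$ be a face-preserving bundle map. Take $\cC\subseteq\cG$ as in Theorem \ref{thm:haar}.

Then there are an invariant open neighbourhood $B\subseteq E$ of the zero section and a face-preserving map $u:\cC\ltimes B\to\cX$ such that, along the zero section, $u=f$ and the vertical derivative of $u$ is $\xi$. In particular, $f$ extends to a morphism of stacks $[\cG\ltimes B]\to[\cX]$.
\end{theorem}

\begin{proof}
The Haar system of $\cG$ pulls back to one on $\cG\ltimes E$, and averaging gives an invariant metric on $E$. For a relatively compact open set $\Omega\subseteq|\cG|$ and $t>0$, let $\cD(\Omega,t)$ consist of the pairs $(g,e)\in\cC\ltimes E$ over $\Omega$ with $|e|<t$. This family is stable and relatively compact.

Near the zero section, define
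\[
u^0_k(g,e)=\rho_k\big(f_k(g)+\xi_k(g)e\big).
\]
Since $f$ and $\xi$ preserve faces, $F(u^0)$ vanishes to second order along the zero section. So its norm on $\cD(\Omega,t)$ is $O(t^2)$. By Theorem \ref{thm:almost}, $Ru^0$ is defined on $\cD(\Omega,t)$ for $t\le t_\Omega$, and it differs from $u^0$ by $O(t^2)$ there. Hence it has the required value and derivative along the zero section.

Since $R$ commutes with restriction, these maps glue to a map on the union of the $\cD(\Omega,t_\Omega)$. This union has the form $\cC\ltimes B$. It is a shrinking of $\cG\ltimes B$, so the last claim follows from Lemma \ref{lem:shrinking}.
\end{proof}

\begin{corollary}[Slice theorem]\label{cor:slice}
Let $\cX$ be any Lie $n$-groupoid, $\cK$ a compact Lie $m$-group, and $f:\cK\to\cX$ a simplicial map with vertex $x$. Then $f$ extends to a morphism $u:[\cK\ltimes B]\to[\cX]$, where $B\subseteq W_x$ is an invariant ball. The map $u_0:B\to\cX_0$ is an embedding, and its derivative at $0$ splits $T_x\cX_0\to W_x$.
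\end{corollary}

\begin{proof}
Taking the class of the last vertex defines $\psi:f^*T\cX\to\cK\ltimes W_x$. Split it by Lemma \ref{lem:splitting} and apply Theorem \ref{thm:exp}.
\end{proof}

\subsection{Linearization}

A morphism of stacks is an \textbf{open embedding} if it is an equivalence onto the restriction to an invariant open subset. We need an inverse function theorem.

\begin{proposition}\label{prop:inverse}
Let $\cL$ and $\cX$ be proper, $\cD$ a shrinking of $\cL$, and $u:\cD\to\cX$ a face-preserving map. Suppose that at $y\in\cD_0$ it induces isomorphisms on the normal space and on $\pi_k$ for all $k\ge1$. Then $[\cL]\to[\cX]$ is an open embedding on an invariant neighbourhood of $y$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:shrinking}, $u$ induces a functor $\tau_1\cL|_{\cD_0}\to\tau_1\cX$ between proper Lie groupoids. It is smooth, because $\cD_1$ maps onto the arrows of the source by a submersion. A small slice $\Sigma$ at $y$ is mapped diffeomorphically onto a transversal $\Sigma'$ which meets the orbit of $u_0(y)$ only in that point.

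Consider the functor $\tau_1\cL|_\Sigma\to\tau_1\cX|_{\Sigma'}$. It commutes with the source submersions. Their fibres over $y$ and $u_0(y)$ are the compact isotropy groups, on which it is an isomorphism. So it is a diffeomorphism between open neighbourhoods of these two fibres. By properness, every arrow between points close to $y$, or close to $u_0(y)$, lies in these neighbourhoods. After replacing $\Sigma$ by a smaller connected slice, the functor is an isomorphism. Thus we have an equivalence of $1$-truncations between the saturations of $\Sigma$ and $\Sigma'$.

Let $k\ge2$. By Corollary \ref{cor:sheaves}, the induced map of homotopy sheaves over $\Sigma$ is a smooth homomorphism $\pi_k(\cL)\to u_0^*\pi_k(\cX)$ of locally trivial bundles of compact abelian Lie groups. Homomorphisms between two such groups form a discrete set, so this map is locally constant in local trivializations. It is an isomorphism at $y$, hence over all of $\Sigma$. Over the saturations, the morphism is therefore a weak equivalence on every stalk.
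\end{proof}

\begin{theorem}[Linearization]\label{thm:linearization}
Let $\cX$ be a proper Lie $n$-groupoid.
\begin{enumerate}
\item Every $x\in\cX_0$ has an invariant open neighbourhood $U$ such that $\cX|_U$ is Morita equivalent to $\cG_x\ltimes B$, for an invariant ball $B\subseteq W_x$.
\item Let $S\subseteq\cX_0$ be a closed invariant submanifold with normal bundle $\nu$. Then the identity of $\cX|_S$ extends to a Morita equivalence $\cX|_S\ltimes B\simeq\cX|_U$, for invariant open neighbourhoods $B\subseteq\nu$ of the zero section and $U\subseteq\cX_0$ of $S$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), apply Corollary \ref{cor:slice} to the inclusion $\cG_x\to\cX$, which induces isomorphisms on all $\pi_k$ with $k\ge1$. Then use Proposition \ref{prop:inverse}.

For (2), let $\cG=\cX|_S$. Each $\cG_k$ is the preimage of $S$ under any vertex map. So $\nu$ is a representation of $\cG$, and the normal bundle $T\cX|_{\cG}/T\cG$ is $\cG\ltimes\nu$. Lemma \ref{lem:splitting} and Theorem \ref{thm:exp} give a morphism $[\cG\ltimes B]\to[\cX]$. By Proposition \ref{prop:inverse}, after shrinking $B$ it is an open embedding near every point.

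The induced map of orbit spaces is then a local homeomorphism of metrizable spaces which restricts to the inclusion of $|\cG|$. As in the proof of the classical tubular neighbourhood theorem, it is injective on a neighbourhood of $|\cG|$. Over this neighbourhood the morphism is an open embedding.
\end{proof}

\begin{corollary}[Rigidity]\label{cor:rigidity}
Let $\cX$ be a proper Lie $n$-groupoid and $p:\cX_0\to N$ an invariant submersion such that $|\cX|\to N$ is proper. Then every $t\in N$ has a neighbourhood $V$ such that $\cX|_{p^{-1}(V)}$ is Morita equivalent to $\cX|_{p^{-1}(t)}\times V$ over $V$.
\end{corollary}

\begin{proof}
We may assume that $N=\R^d$ and $t=0$. Let $\cG=\cX|_{p^{-1}(0)}$. Its orbit space is compact, and $dp$ identifies its normal representation with the trivial one. Theorem \ref{thm:linearization} gives an open embedding of $[\cG\times B]$ for a ball $B\subseteq\R^d$. It pulls $p$ back to an invariant function $p'(s,w)=w+O(|w|^2)$.

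By compactness of $|\cG|$, the map $(s,w)\mapsto(s,p'(s,w))$ induces an isomorphism from an invariant neighbourhood of $\cG\times0$ onto some $\cG\times V$. So we obtain an open embedding of $[\cG\times V]$ over $V$. Its image contains the central fibre. Since $|\cX|\to N$ is proper, it contains all nearby fibres.
\end{proof}

\begin{example}\label{ex:sharp}
None of the higher conditions in Definition \ref{def:proper} can be omitted. For $k\ge2$ and $t\in\R$, consider the complex $\R\to S^1$, $a\mapsto e^{ita}$, placed in degrees $k$ and $k-1$. The Dold--Kan correspondence turns this family into a Lie $k$-groupoid with $\cX_0=\R$. It satisfies Definition \ref{def:proper} in every dimension except $k$, and $\cX_1\to\cX_0\times\cX_0$ is proper. The group $\pi_{k-1}$ is $S^1$ at $t=0$ and trivial elsewhere, whereas it is constant in the linear model. So $\cX$ is not linearizable at $0$.
\end{example}

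\section{The shifted Darboux theorem}

\subsection{Shifted symplectic forms and the canonical model}

On forms on $\cX_k$, let $D=\delta+(-1)^kd$. A \textbf{closed $n$-shifted $2$-form} is a sum $\omega=\sum_{k=0}^n\omega_k$ with $\omega_k\in\Omega^{n+2-k}(\cX_k)$ and $D\omega=0$. Two of them are \textbf{gauge equivalent} if they differ by $D\eta$, where all components of $\eta$ have form degree at least $2$. Since sheaves of forms are fine, gauge classes are classes in the hypercohomology of $[\cX]$ with values in $\Omega^{\ge2}$. In particular, they are the same on a shrinking, and they pull back along morphisms of stacks.

Following \cite{CZ23}, a normalized closed $\omega$ is \textbf{symplectic} if its IM-pairing $\lambda_\omega$ is non-degenerate on the homology of the tangent complex; see also \cite[\S4]{RZ24}. We need only one component. For a Lie $n$-groupoid,
\[
\fa_x:=H_n(T\cX)_x=\{a\in T_{\unit_x}\cX_n\mid d_ia=0\text{ for all }i\}.
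\]
Up to sign, the component in degrees $(0,n)$ is
\begin{equation}\label{eq:pairing}
\lambda_\omega:W_x\times\fa_x\to\R,\qquad \lambda_\omega([v],a)=\omega_n(\unit_v,a).
\end{equation}

Let $\cG$ be a compact Lie $n$-group. Then $\fa=H_n(T\cG)$ is the Lie algebra of $\pi_n(\cG)$. We apply Proposition \ref{prop:duals} to the levelwise tensor product $T\cG\otimes(\cG\ltimes\fa^*)$ and the invariant element $\id_{\fa}$. This gives $\vartheta\in\Omega^1(\cG_n,\fa)$, with $\vartheta(a)=a$ for $a\in\fa$, such that the \textbf{tautological form}
\[
\theta\in\Omega^1(\cG_n\times\fa^*),\qquad\theta_{(g,\phi)}=\langle\phi,\vartheta_g\rangle,
\]
satisfies $\delta\theta=0$ on $\cG\ltimes\fa^*$. It is unique up to a coboundary $\delta\gamma$. Since $d\delta\gamma=D(d\gamma)$, the closed $n$-shifted $2$-form $d\theta$ is canonical up to gauge equivalence.

\begin{remark}
We may choose $\theta$ normalized. It is then an $n$-shifted simplicial pairing between $\cG\ltimes\fa^*$ and $T\cG$. Over the base point, its induced map in the sense of \cite[\S4]{RZ24} identifies $\fa^*$ with $\pi_0$ of the $n$-dual of the tangent space. This is why we call $\cG\ltimes\fa^*$ the degree zero part of the $n$-cotangent of $\cG$. For $n=1$ it is the whole cotangent groupoid, $\vartheta$ is the Maurer--Cartan form, and $\theta$ is the Liouville form.
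\end{remark}

\subsection{The normal form}

\begin{theorem}[Shifted Darboux theorem]\label{thm:darboux}
Let $(\cX,\omega)$ be an $n$-shifted symplectic Lie $n$-groupoid, and let $x$ be a point whose isotropy $n$-group $\cG$ is compact. Then there are an invariant open neighbourhood $B$ of $0\in\fa^*$ and a morphism $u:[\cG\ltimes B]\to[\cX]$ with the following properties.
\begin{enumerate}
\item $u$ extends the inclusion of $\cG$. It embeds $B$ in $\cX_0$, and it induces an isomorphism $T_0B\cong W_x$.
\item $u^*\omega$ is gauge equivalent to $d\theta+\pr^*(\omega|_{\cG})$, where $\pr:\cG\ltimes B\to\cG$ is the projection.
\item If $\cX$ is proper, then $u$ is a Morita equivalence onto an invariant open neighbourhood of $x$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Corollary \ref{cor:slice}, we have a ball $B\subseteq W=W_x$ and a face-preserving map $u:\cC\ltimes B\to\cX$. If $\cX$ is proper, we may assume by Proposition \ref{prop:inverse} that it induces an open embedding. Let $\cL=\cG\ltimes B$. Choose a closed form $\omega'$ on $\cL$ whose restriction to $\cC\ltimes B$ is gauge equivalent to $u^*\omega$. Then $\omega'|_{\cG}$ is gauge equivalent to $\omega|_{\cG}$, because this holds on $\cC$.

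\step{1} We show that $\omega'$ is exact up to the magnetic term. The dilations of $B$ are simplicial maps of $\cL$. So the homotopy operator $I$ of the Poincar\'e lemma commutes with $\delta$, and $dI\alpha+Id\alpha=\alpha-\pr^*(\alpha|_{\cG})$. Using $D\omega'=0$, we find
\[
\omega'-\pr^*(\omega'|_{\cG})=D\sum_{k=0}^n(-1)^kI\omega'_k .
\]
The terms with $k<n$ have form degree at least $2$. Hence $\omega'$ is gauge equivalent to $\pr^*(\omega|_{\cG})+d\beta$, where $\beta=I\omega'_n\in\Omega^1(\cL_n)$. We have $\delta\beta=0$, and $\beta$ vanishes along the zero section.

\step{2} We construct a moment map. Consider the exact sequence of higher vector bundles over $\cL$
\[
0\to\cL\ltimes W\to T\cL\to\pr^*T\cG\to0 .
\]
By Proposition \ref{prop:duals}, $H^n_{\rm lin}(\cL\ltimes W)=0$. So $[\beta]\in H^n_{\rm lin}(T\cL)$ comes from $H^n_{\rm lin}(\pr^*T\cG)$. By the same proposition, this group is the space of smooth equivariant maps $J:B\to\fa^*$. Such a $J$ defines a simplicial map $\cL\to\cG\ltimes\fa^*$, and $J^*\theta$ is a cocycle representing it. Thus $\beta=J^*\theta+\delta\gamma$ for some $J$ and $\gamma$. Evaluating at $(\unit,0)$ on $a\in\fa$ gives $J(0)=0$.

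It follows that $\omega'$ is gauge equivalent to $\pr^*(\omega|_{\cG})+J^*d\theta$. In particular, on $\cC_n\times B$,
\begin{equation}\label{eq:top}
u_n^*\omega_n=\pr^*(\omega_n|_{\cG_n})+d\langle J,\vartheta\rangle+\delta\eta
\end{equation}
for some $2$-form $\eta$ on $\cC_{n-1}\times B$.

\step{3} We show that $J$ is a chart. Fix $a\in\fa$, which equals $\fa_x$ by Lemma \ref{lem:isotropy}. Let $\ell=\omega_n(\cdot,a)$ on $T_{\unit_x}\cX_n$. All faces of $s_ja$ vanish, except that $d_js_ja=d_{j+1}s_ja=a$. Inserting $s_ja$ into $\delta\omega_n=0$ gives $\ell d_j=\ell d_{j+1}$ for $0\le j\le n$. Hence $\ell d_0=\ell d_{n+1}$, and composing with $s_n$ gives $\ell=\ell d_0s_n$. After $n$ iterations we get $\ell(v)=\ell(\unit_{v_n})$, where $v_n$ is the last vertex of $v$.

Now evaluate \eqref{eq:top} at $(\unit,0)$ on the vectors $w\in W$ and $a\in\fa$. The last vertex of $du_n(w)$ is $du_0(w)$, which represents $w$. So the left-hand side is $\lambda_\omega(w,a)$. On the right, the first term vanishes because $w$ is vertical, and the last one vanishes because all faces of $a$ are zero. Therefore
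\[
\langle dJ_0(w),a\rangle=\lambda_\omega(w,a).
\]
Since \eqref{eq:pairing} is non-degenerate, $J$ is an equivariant diffeomorphism from a smaller ball onto a neighbourhood of $0\in\fa^*$. The morphism $u\circ J^{-1}$ has the required properties.
\end{proof}

\begin{example}
For $n=1$ the magnetic term is a multiplicative $2$-form on a Lie group, so it vanishes. We recover the model $T^*K\rightrightarrows\mathfrak k^*$ of \cite{Zun06}.

For $n=2$, let $\cG$ be the nerve of a compact Lie group of positive dimension, with the form defined by an invariant inner product \cite{CZ23}. Then $\fa=0$ and the form consists of the magnetic term alone.

For $\cG=K(T,n)$, the model is $K(T,n)\times\mathfrak t^*$, and $d\theta=\sum_id\phi_i\wedge\vartheta_i$ is the action-angle form on its $n$-th level $T\times\mathfrak t^*$.
\end{example}

For $n\ge2$, the action coordinates of the last example exist in general. The next result is a higher version of the integral affine structures of \cite{Zun06,CFM19}. In contrast with $n=1$, regularity is automatic.

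\begin{proposition}\label{prop:affine}
Let $(\cX,\omega)$ be a proper $n$-shifted symplectic Lie $n$-groupoid with $n\ge2$. Then the orbits have locally constant codimension. The pairing $\lambda_\omega$ maps $\Lambda=\ker(\exp:\fa\to\pi_n(\cX))$ onto an invariant lattice in their conormal bundle, locally spanned by closed $1$-forms. Thus $|\cX|$ is an integral affine orbifold.
\end{proposition}

\begin{proof}
By non-degeneracy, $\dim W_x=\dim\fa_x=\dim A_x$. This is locally constant by Theorem \ref{thm:postnikov}. So $\tau_1\cX$ is a regular proper Lie groupoid, and its orbit space is an orbifold.

A local section $\gamma$ of $\Lambda$ defines a circle action $z\mapsto\exp(t\gamma)\cdot z$ on the $n$-simplices whose last vertex lies in its domain. Let $\zeta$ be its generator, and put $\alpha=\iota_\zeta\omega_n$. Given an edge $e$, let $\gamma'$ be the local section obtained by transport along edges near $e$, and let $\alpha'$ be the corresponding form.

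Consider the $(n+1)$-simplices with last edge near $e$. By \eqref{eq:addition}, for each $j\le n$ the circle acts on them by moving only the faces $d_j$ and $d_{j+1}$. Inserting these generators into $\delta\omega_n=0$ gives
\[
d_0^*\alpha=\dots=d_n^*\alpha=d_{n+1}^*\alpha'.
\]
For degenerate $e$, pulling back by $s_n$ gives $\alpha=(d_0s_n)^*\alpha$. So $\alpha$ is the pullback of $\alpha_0=-\lambda_\omega(\cdot,\gamma)$ along the last vertex. For general $e$, the same identity reads $d_0^*\alpha_0=d_1^*\alpha'_0$ on $\cX_1$, which is invariance.

Finally, $\iota_\zeta d\omega_n=\pm\iota_\zeta\delta\omega_{n-1}=0$, because the action fixes all faces. Hence the Lie derivative of $\omega_n$ along $\zeta$ equals $d\alpha$. The former has average zero over the circle, and the latter is circle invariant. So $d\alpha=0$, and $\alpha_0$ is closed.
\end{proof}

\end{document}
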